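\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\Prob}{\mathbb P}
\newcommand{\RP}{\mathbb{RP}^{d-1}}
\newcommand{\Dsc}{\mathscr D}
\newcommand{\Bk}{\mathcal B}
\newcommand{\Ck}{\mathcal C}
\newcommand{\Ek}{\mathcal E}
\newcommand{\Fk}{\mathcal F}
\newcommand{\Lk}{\mathcal L}
\newcommand{\Yk}{\mathcal Y}
\newcommand{\pb}{\boldsymbol p}
\newcommand{\ee}{\mathbf e}
\newcommand{\bi}{\mathbf i}
\newcommand{\bw}{\mathbf w}
\newcommand{\eps}{\varepsilon}
\newcommand{\lam}{\lambda}
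\newcommand{\muhat}{\widehat\mu}
\newcommand{\Dh}{\dim_{\rm H}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title{Fourier decay for general self-affine measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a set $E\subset\C$ of Hausdorff dimension zero with the following property: if an affinely irreducible iterated function system $\{A_jx+a_j\}_{j=1}^m$ in $\R^d$ contains one map whose linear part has no eigenvalue in $E$, then its self-affine measures have power Fourier decay. The matrices need not be equal, commuting, or diagonalizable. No countable set has this property. We also prove power decay with no exceptions, in every dimension, when the $A_j$ generate a totally irreducible group which is unbounded modulo scalars.
\end{abstract}

\maketitle

\section{Introduction}

Write $\ee(t)=e^{-2\pi i t}$, so that the Fourier transform of a Borel probability measure $\mu$ on $\R^d$ is
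$$
\muhat(\xi)=\int \ee(\langle \xi,x\rangle)\,d\mu(x).
$$
Measures whose transform vanishes at infinity are known as {\em Rajchman measures}. Applications, for instance to absolute continuity, usually require a rate.

\begin{defi}
Given $\alpha>0$, let $\Dsc_d(\alpha)$ be the class of probability measures on $\R^d$ with $|\muhat(\xi)|=O(|\xi|^{-\alpha})$ as $|\xi|\to\infty$. The members of $\Dsc_d=\bigcup_{\alpha>0}\Dsc_d(\alpha)$ have {\em power Fourier decay}.
\end{defi}

By an iterated function system (IFS) we mean a tuple $\Phi=\{f_j(x)=A_jx+a_j\}_{j=1}^m$ of maps of $\R^d$, where $m\ge2$ and the $A_j$ are invertible and are contractions in a common norm. For a probability vector $\pb>0$ (all entries positive), the {\em self-affine measure} $\mu=\mu(\Phi,\pb)$ is the unique probability measure satisfying
$$
\mu=\sum_{j=1}^m p_j\,\mu\circ f_j^{-1}.
$$
Its support is the attractor of $\Phi$. For a word $w=w_1\ldots w_n$ in the alphabet $\{1,\dots,m\}$ we put $|w|=n$, $A_w=A_{w_1}\cdots A_{w_n}$ and $p_w=p_{w_1}\cdots p_{w_n}$.

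The IFS is {\em homogeneous} if the $A_j$ coincide, and {\em self-similar} if they are similitudes. It is {\em affinely irreducible} if no affine hyperplane contains its attractor; otherwise $\mu$ is not even Rajchman. It is {\em linearly irreducible} if the $A_j$ have no common invariant subspace other than $0$ and $\R^d$. A group of matrices is {\em totally irreducible} if it preserves no finite union of nonzero proper subspaces.

\subsection{Background}
For Bernoulli convolutions, which come from $\{\lam x,\lam x+1\}$, Erd\H{o}s \cite{Erd40} proved power decay for almost every $\lam$. Kahane \cite{Kah} saw that the exceptional set has Hausdorff dimension zero. Exceptions do occur, at reciprocals of Pisot and Salem numbers; see \cite{PSS}. Shmerkin and Solomyak adapted this Erd\H{o}s--Kahane argument to varying digits \cite{SS1} and to complex $\lam$ \cite{SS2}. Solomyak \cite{Sol21} extended it to non-homogeneous systems on the line, again with a zero-dimensional exceptional set of contraction ratios.

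Our starting point is Solomyak's theorem \cite{Sol22} on homogeneous systems in $\R^d$: for Lebesgue almost every real diagonal contraction $A$, all affinely irreducible systems $\{Ax+a_j\}$ give measures in $\Dsc_d$. He noted that the exceptional set has dimension at least $d-1$, and asked about complex eigenvalues and Jordan blocks. In \cite{Sol25} he treated homogeneous self-similar systems in two cases. If the digits affinely span $\R^d$ and the rotation is fixed, the exceptional ratios form a set of dimension zero. Under affine irreducibility alone, he obtained power decay for almost every similitude, but only for even $d$. The Rajchman property is better understood; see Rapaport \cite{Rap} for self-similar systems and Feng and Yi \cite{FY} for homogeneous self-affine ones.

A different group of results exploits non-commutativity. Li and Sahlsten \cite{LS} considered the case when the $A_j$ generate a totally irreducible group whose image in $PGL(d,\R)$ is not relatively compact. They proved power decay for $d=2,3$, and for larger $d$ under a further hypothesis on the Zariski closure. For self-similar systems, the method of Lindenstrauss and Varj\'u \cite{LV} gives power decay under a spectral gap assumption on the rotations; see \cite{Sah}. Baker, Khalil and Sahlsten \cite{BKS} obtained polylogarithmic decay for self-similar measures under Diophantine conditions.

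\subsection{Statement of results}
Our main theorem makes no structural assumption on the linear parts. A single exceptional set serves for all dimensions and all systems.

\begin{theorem}\label{th-main}
There is a set $E\subset\C$ with $\Dh E=0$ such that the following holds for every $d\ge1$. Let $\Phi$ be an affinely irreducible IFS in $\R^d$, and suppose that for at least one nonempty word $w$ the matrix $A_w$ has no eigenvalue in $E$. Then $\mu(\Phi,\pb)\in\Dsc_d$ for all $\pb>0$.
\end{theorem}

We derive it from a version with a uniform exponent. For $\kappa\in(0,\frac12]$, call $\Phi$ {\em $\kappa$-bounded} if, in the Euclidean operator norm,
$$
\|A_j^{-1}\|\le\kappa^{-1}\quad\text{and}\quad \|A_w\|\le\kappa^{-1}(1-\kappa)^{|w|}\qquad\text{for all $j$ and $w$}.
$$
Every IFS is $\kappa$-bounded for small $\kappa$. We write $\pb\ge\kappa$ if $\min_jp_j\ge\kappa$.

\begin{theorem}\label{th-quant}
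Given $d\ge 1$, $\kappa\in(0,\frac12]$ and $\beta\in(0,1)$, there are $\alpha>0$ and $\Ek\subset\C$ with $\Dh\Ek\le\beta$ such that $\mu(\Phi,\pb)\in\Dsc_d(\alpha)$ whenever $\Phi$ is a $\kappa$-bounded affinely irreducible IFS in $\R^d$, $\pb\ge\kappa$, and $A_w$ has no eigenvalue in $\Ek$ for some nonempty word $w$.
\end{theorem}

\begin{proof}[Reduction of Theorem~\ref{th-main} to Theorem~\ref{th-quant}]
Let $\Ek(d,M,k)$ be the set obtained for $\kappa=1/M$ and $\beta=1/k$, and put
$$
E=\bigcup_{d\ge1}\ \bigcup_{M\ge2}\ \bigcap_{k_0\ge2}\ \bigcup_{k\ge k_0}\Ek(d,M,k).
$$
Then $\Dh E=0$. Given $\Phi$ and $\pb$, choose $M$ so that $\Phi$ is $1/M$-bounded and $\pb\ge1/M$. If the finite spectrum of $A_w$ misses $E$, it misses $\Ek(d,M,k)$ for all large $k$.
\end{proof}

Part (i) of the next corollary gives the sharp form of the theorem of \cite{Sol22} and extends it to all matrices. Part (ii) removes the assumptions of homogeneity, spanning digits and even dimension from the decay theorems of \cite{Sol25}.

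\begin{corollary}\label{cor}
{\bf (i)} Call an invertible contraction $A$ exceptional if $\mu(\Phi,\pb)\notin\Dsc_d$ for some affinely irreducible $\Phi=\{Ax+a_j\}$ and some $\pb>0$. The set of exceptional matrices has Hausdorff dimension exactly $d^2-1$, and the set of exceptional diagonal matrices has Hausdorff dimension exactly $d-1$.

{\bf (ii)} There is a set $E_0\subset\R$ with $\Dh E_0=0$ such that $\mu(\Phi,\pb)\in\Dsc_d$ for every affinely irreducible self-similar IFS with at least one contraction ratio outside $E_0$, whatever the dimension, the orthogonal parts, and $\pb>0$.
\end{corollary}

\begin{proof}[Proof (derivation)]
The set $E_0=\{|z|:z\in E\}$ gives (ii). For (i), the same argument works in both spaces of matrices. Matrices with a multiple eigenvalue lie in a proper algebraic subset. Elsewhere the modulus of each eigenvalue is locally a smooth function, and it has no critical points because it is homogeneous of degree one. The preimage of $E_0$ under such a function has codimension at least one.

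Conversely, suppose that $A^t\xi=\xi/3$ with $\xi\ne0$. Take $a_1=0$ and a basis $a_2,\dots,a_{d+1}$ with $\langle\xi,a_j\rangle=1$. Then
$$
\muhat(3^n\xi)=\prod_{k\ge1}\bigl(p_1+(1-p_1)\ee(3^{-k})\bigr)\neq0
$$
for all $n\ge 0$. So every $A$ with eigenvalue $1/3$ is exceptional.
\end{proof}

Irreducibility of the linear parts leads to stronger conclusions. In the first of these, all parameters of the system are confined to a zero-dimensional set, up to a change of coordinates. For $d=1$ it contains the theorem of \cite{Sol21}.

\begin{theorem}\label{th-irred}
For all $d,m$ there is a set $\Fk\subset(\R^{d\times d}\times\R^d)^m$ with $\Dh\Fk=0$ such that the following holds. If $\Phi$ is affinely and linearly irreducible and is not affinely conjugate to an element of $\Fk$, then $\mu(\Phi,\pb)\in\Dsc_d$ for all $\pb>0$.
\end{theorem}

The second has no exceptional set. It shows that the additional hypothesis in \cite{LS} can be dropped.

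\begin{theorem}\label{th-noinv}
Let $\Phi$ be affinely irreducible, and suppose that no probability measure on the projective space $\RP$ is invariant under all the transposes $A_j^t$. Then $\mu(\Phi,\pb)\in\Dsc_d$ for all $\pb>0$. In particular, this holds if the $A_j$ generate a totally irreducible group whose image in $PGL(d,\R)$ is not relatively compact.
\end{theorem}

One might hope to make $E$ countable in Theorem~\ref{th-main}. This is impossible, already on the line.

\begin{prop}\label{prop-sharp}
Let $b=6^K$ for an integer $K\ge2$. For $\lam\in(1/b,1)$ let $\nu_\lam$ be the self-similar measure of $\{\lam x,\ (b\lam)^{-1}x+1\}$ with probabilities $(\frac12,\frac12)$. Then $\nu_\lam\notin\Dsc_1$ for a dense $G_\delta$ set of $\lam$.
\end{prop}

\begin{remark}
{\bf (a)} By Proposition~\ref{prop-sharp}, any set $E$ as in Theorem~\ref{th-main} contains a residual subset of $(0,1)$. Hence it is uncountable, and its packing dimension is at least one.

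{\bf (b)} Only the spectrum matters in Theorem~\ref{th-main}, so complex eigenvalues and Jordan blocks are covered. Unlike the uniform statement in \cite{Sol22}, Theorem~\ref{th-quant} needs no separation between the eigenvalues.

{\bf (c)} The sets $E$ and $\Fk$ are not explicit. We do not decide whether a countable set suffices for homogeneous systems, or whether there are any exceptions among self-similar systems with dense rotations in dimension $d\ge3$.
\end{remark}

\subsection{Large Fourier coefficients}
All the decay results come from a uniform version of the following estimate.

\begin{theorem}\label{th-flat}
Let $\Phi$ be affinely irreducible, $\pb>0$ and $\mu=\mu(\Phi,\pb)$. For every $\delta>0$ there is $\eps>0$ such that, for $T\ge1$, the set $\{|\xi|\le T:\ |\muhat(\xi)|\ge T^{-\eps}\}$ can be covered by $O(T^\delta)$ unit balls.
\end{theorem}

On the line such estimates are due to Kaufman \cite{Kau} and Tsujii \cite{Tsu}. Khalil \cite{Kha} proved them in $\R^d$ under a local non-concentration condition, which self-affine measures may violate. Algom and Khalil \cite{AK} proved them for self-similar measures pushed onto non-degenerate curves; on the moment curve these measures are self-affine. We use a transfer operator on band-limited functions. This requires no convolution structure.

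To pass from frequencies to parameters, we expand the coding map of the IFS in a Taylor series with respect to all its parameters. The derivatives up to a given order again have a self-affine distribution, in a space of higher dimension. (Rapaport and Varj\'u \cite{RV} used measures of this kind in dimension theory.) A small change of the IFS thus becomes a change of frequency for one fixed measure. That measure can be degenerate or nearly so, and we obtain uniform estimates by working with an intrinsic norm.

\section{Proofs}

We begin with two elementary facts about a real normed space of dimension $n\ge1$. A set is {\em $\rho$-separated} if its points are at mutual distance at least $\rho$. By comparing volumes,
\begin{equation}\label{vol}
\#\Lambda\le(1+2R/\rho)^n\quad\text{for every $\rho$-separated $\Lambda$ in a ball of radius $R$}.
\end{equation}
Next, for every linear operator $Q$ on the space and every vector $Y$,
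\begin{equation}\label{det}
|\det Q|\cdot\|Y\|\le n^{n/2}\,\|Q\|^{n-1}\,\|QY\|.
\end{equation}
For a Euclidean norm this holds with constant one, by the singular value decomposition. The general case follows from John's theorem.

Let $\Sigma=\{1,\dots,m\}^\N$, let $\Prob_{\pb}$ be the Bernoulli measure on $\Sigma$, and let $o=111\ldots$ Denote by $\Ck$ the space of real continuous functions on $\Sigma$ which vanish at $o$, with the norm
$$
\|Y\|=\max Y-\min Y.
$$
Note that $\max|Y|\le\|Y\|\le2\max|Y|$. For a word $v$ define $S_v:\Ck\to\Ck$ by
$$
S_vY(\omega)=Y(v\omega)-Y(vo).
$$
Then $S_{uv}=S_vS_u$, and $\|S_vY\|$ is the oscillation of $Y$ on the cylinder $[v]$. In particular, $\|S_v\|\le1$. The function
$$
F_{\pb}(Y)=\int\ee(Y)\,d\Prob_{\pb}
$$
is $2\pi$-Lipschitz on $\Ck$, and for every $k$ it satisfies
\begin{equation}\label{rec}
F_{\pb}(Y)=\sum_{|v|=k}p_v\,\ee(Y(vo))\,F_{\pb}(S_vY).
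\end{equation}

Fix $d,m,\kappa$. Let $H$ be the set of $\kappa$-bounded systems with $a_1=0$ and $|a_j|\le1$ for all $j$. It is a bounded subset of $\R^{n_*}$, where $n_*=md^2+(m-1)d$. Conjugation by a translation and a homothety moves any $\kappa$-bounded IFS into $H$, without changing the linear parts or the rate of decay. So we may always assume that $\Phi\in H$. Put
\begin{equation}\label{coding}
\Pi_\Phi(\omega)=\sum_{k\ge0}A_{\omega_1\ldots\omega_k}a_{\omega_{k+1}},\qquad Y_{\Phi,\xi}=\langle\xi,\Pi_\Phi\rangle\in\Ck .
\end{equation}
The measure $\mu=\mu(\Phi,\pb)$ is the image of $\Prob_{\pb}$ under $\Pi_\Phi$, and
\begin{equation}\label{dict}
\muhat(\xi)=F_{\pb}(Y_{\Phi,\xi}),\qquad S_vY_{\Phi,\xi}=Y_{\Phi,A_v^t\xi},\qquad \|Y_{\Phi,\xi}\|\le2\kappa^{-2}|\xi|.
\end{equation}
If $\Phi$ is affinely irreducible, the linear map $\xi\mapsto Y_{\Phi,\xi}$ is injective, so for some $c_\Phi>0$,
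\begin{equation}\label{lower}
\|Y_{\Phi,\xi}\|\ge c_\Phi|\xi|.
\end{equation}

\subsection{Proof of Theorem~\ref{th-quant}}
Since $\pb\ge\kappa$ forces $m\le1/\kappa$, we may keep $m$ fixed. The ``bad set'' at scale $T$ will be a set of functions:
$$
\Bk_T(\alpha)=\bigl\{Y_{\Phi,\xi}:\ \Phi\in H,\ |\xi|\le T,\ |F_{\pb}(Y_{\Phi,\xi})|\ge T^{-\alpha}\ \text{for some }\pb\ge\kappa\bigr\}.
$$
Call a subspace $V\subset\Ck$ {\em $(D,\kappa)$-admissible} if $\dim V\le D$ and, for every nonempty word $v$, we have $S_vV\subset V$ and all complex eigenvalues $\lam$ of $S_v|_V$ satisfy
$$
\kappa^{|v|}\le|\lam|\le1-\kappa.
$$
The theorem rests on two propositions, the first of which is used to prove the second.

\begin{prop}\label{prop-flat}
Given $D,\kappa$ and $\delta>0$, there are $\eps,C>0$ such that for every $(D,\kappa)$-admissible $V$, every $\pb\ge\kappa$ and every $T\ge1$, the set
$$
\{Y\in V:\ \|Y\|\le T,\ |F_{\pb}(Y)|\ge T^{-\eps}\}
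$$
can be covered by $CT^\delta$ balls of radius $1$.
\end{prop}

\begin{prop}\label{prop-cover}
For every $\delta\in(0,1)$ there is $\alpha=\alpha(d,m,\kappa,\delta)>0$ such that, for all large $T$, there is a set $\Yk_T\subset\Bk_T(\alpha)$ with $\#\Yk_T\le T^\delta$ which comes within distance $4$ of every element of $\Bk_T(\alpha)$.
\end{prop}

We first deduce the theorem. Let $\delta,\alpha,\Yk_T$ be as in Proposition~\ref{prop-cover}, with $T$ running through large powers of $2$. Suppose that $\Phi\in H$, $\pb\ge\kappa$ and $\mu(\Phi,\pb)\notin\Dsc_d(\alpha)$. Then $|\muhat(\xi)|\ge|\xi|^{-\alpha}$ for arbitrarily large $\xi$. Hence for infinitely many $T$ there are $\xi$ and $Y'$ with
\begin{equation}\label{approx}
T/2<|\xi|\le T,\qquad Y'\in\Yk_T,\qquad \|Y_{\Phi,\xi}-Y'\|\le4.
\end{equation}

Take $\delta=\beta/(2d^2)$. For each $Y'\in\Yk_T$ fix a representation $Y'=Y_{\Phi',\xi'}$ with $\Phi'=\{A_j'x+a_j'\}\in H$. Let $E_{w,T}$ be the union of the discs of radius $T^{-1/(2d^2)}$ centered at the eigenvalues of the corresponding matrices $A'_w$. There are at most $dT^\delta$ such discs. Therefore the set
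$$
\Ek=\bigcup_{|w|\ge1}\ \bigcap_{T_0}\ \bigcup_{T\ge T_0}E_{w,T}
$$
has Hausdorff dimension at most $\beta$.

Now let $\Phi$ be affinely irreducible and assume \eqref{approx}. Let $w$ be any nonempty word, and let $P$ be the characteristic polynomial of $A'_w$. Its roots lie in the unit disc, so the moduli of its coefficients sum to at most $2^d$. Thus $\|P(S_w)\|\le2^d$ and $\|P(A_w^t)\|\le2^d/\kappa$. By \eqref{dict} and the Cayley--Hamilton theorem, $P(S_w)Y'=0$. Together with \eqref{lower} this gives
$$
c_\Phi\,|P(A_w^t)\xi|\le\|P(S_w)Y_{\Phi,\xi}\|=\|P(S_w)(Y_{\Phi,\xi}-Y')\|\le2^{d+2}.
$$
Let $\lam_i$ and $\lam'_l$ be the eigenvalues of $A_w$ and $A'_w$, listed with multiplicity. By \eqref{det},
$$
\prod_{i,l=1}^d|\lam_i-\lam_l'|=|\det P(A_w^t)|=O_\Phi(1/T).
$$
One of the factors is therefore $O_\Phi(T^{-1/d^2})$, so $A_w$ has an eigenvalue in $E_{w,T}$ once $T$ is large. This happens for infinitely many $T$, and some eigenvalue occurs infinitely often. That eigenvalue lies in $\Ek$. Since $w$ was arbitrary, Theorem~\ref{th-quant} follows, subject to the two propositions.

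\begin{proof}[Proof of Proposition~\ref{prop-cover}, assuming Proposition~\ref{prop-flat}]
Let $\Phi_0\in H$, and let $\Phi\in\C^{n_*}$ be a complex parameter with $|\Phi-\Phi_0|\le\kappa^2/2$. Expand a product of $k$ matrices of $\Phi$ around $\Phi_0$. A term containing $s$ perturbations has at most $s+1$ unperturbed blocks, so
$$
\|A_w\|\le\sum_{s=0}^k\binom ks\kappa^{-s-1}(1-\kappa)^{k-s}\Bigl(\frac{\kappa^2}2\Bigr)^s=\kappa^{-1}\Bigl(1-\frac\kappa2\Bigr)^k,\qquad |w|=k.
$$
Thus the series \eqref{coding} converges uniformly on this complex ball. Its sum is holomorphic in $\Phi$, jointly continuous, and bounded in terms of $\kappa$. By Cauchy's formula, its partial derivatives $\partial^\bi\Pi$ at $\Phi_0$ are continuous in $\omega$. Moreover, for $|\Phi-\Phi_0|\le\kappa^2/4$ the Taylor polynomial of degree $r$ approximates $\Pi_\Phi(\omega)$ with error $O_r(|\Phi-\Phi_0|^{r+1})$, uniformly in $\omega$ and $\Phi_0$.

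Let $V_r(\Phi_0)$ be the real span of the coordinates of the functions $\partial^\bi\Pi$ with $|\bi|\le r$. It is a subspace of $\Ck$, because $\Pi_\Phi(o)=0$ identically. Its dimension is at most $D=d\binom{n_*+r}{r}$. Differentiating the identity $\Pi_\Phi(v\omega)-\Pi_\Phi(vo)=A_v\Pi_\Phi(\omega)$ at $\Phi_0$ gives
$$
S_v\,\partial^\bi\Pi=A_v\,\partial^\bi\Pi+\sum_{\bi'\le\bi,\ \bi'\neq\bi}\binom{\bi}{\bi'}(\partial^{\bi-\bi'}A_v)\,\partial^{\bi'}\Pi .
$$
So $V_r(\Phi_0)$ is invariant, and the restriction of $S_v$ to it is a quotient of a block triangular operator with all diagonal blocks equal to $A_v^t$. Its eigenvalues are thus eigenvalues of the matrix $A_v$ of $\Phi_0$. Their moduli lie in $[\kappa^{|v|},(1-\kappa)^{|v|}]$, by $\kappa$-boundedness. We have shown that
\begin{equation}\label{adm}
V_r(\Phi_0)\ \text{is $(D,\kappa)$-admissible for every }\Phi_0\in H.
\end{equation}

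Fix an integer $r\ge8n_*/\delta$. Let $\eps$ be given by Proposition~\ref{prop-flat} for $D$, $\kappa$ and $\delta/8$, and put $\alpha=\min\{\eps,\delta/(8m)\}$. Choose a $T^{-2/r}$-dense subset of $H$ and a $T^{-2\alpha}$-dense subset of $\{\pb\ge\kappa\}$, each with $O(T^{\delta/4})$ elements.

Let $Y=Y_{\Phi,\xi}\in\Bk_T(\alpha)$, with $\Phi,\xi,\pb$ as in the definition of this set. Let $\Phi_0$ and $\pb'$ be the nearest points of the two nets. For large $T$, Taylor's formula gives $\widetilde Y\in V_r(\Phi_0)$ with
$$
\|Y-\widetilde Y\|\le1/T,\qquad \|\widetilde Y\|\le T^2.
$$
By \eqref{dict} there is $N=O(\log T)$ such that $\|S_vY\|\le1/T$ whenever $|v|=N$. Then \eqref{rec} gives
$$
|F_{\pb}(Y)-F_{\pb'}(Y)|\le\sum_{|v|=N}|p_v-p'_v|+\frac{4\pi}T\le N\sum_j|p_j-p_j'|+\frac{4\pi}T=O(T^{-2\alpha}\log T).
$$
Consequently $|F_{\pb'}(\widetilde Y)|\ge T^{-\alpha}/2\ge (T^2)^{-\eps}$ for large $T$.

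Apply Proposition~\ref{prop-flat} at scale $T^2$. For each pair $(\Phi_0,\pb')$, the possible $\widetilde Y$ lie in $O(T^{\delta/4})$ unit balls. Hence $\Bk_T(\alpha)$ is covered by $O(T^{3\delta/4})$ balls of radius $2$. Form $\Yk_T$ by choosing one point of $\Bk_T(\alpha)$ from each ball that meets it.
\end{proof}

\subsection{Proof of Proposition~\ref{prop-flat}}
Fix a nonzero $(D,\kappa)$-admissible space $V$ and $\pb\ge\kappa$. It is essential that no constant below depends on $V$ or $\pb$. We first show that the conditions on eigenvalues imply uniform bounds on norms.

\begin{lemma}\label{lem-unif}
There are $c\in(0,1)$ and $L\in\N$, depending only on $D$ and $\kappa$, such that for all words $v$ and all $Y\in V$,
$$
c^{|v|}\|Y\|\le\|S_vY\|\le2^{-\lfloor|v|/L\rfloor}\|Y\|.
$$
\end{lemma}

\begin{proof}
Applying \eqref{det} to $S_j|_V$ gives the lower bound with $c=\kappa^DD^{-D/2}$. For a nonempty word $u$, the operator $I-S_u$ on $V$ has norm at most $2$ and determinant at least $\kappa^D$ in modulus. So \eqref{det} also gives
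$$
\|Z-S_uZ\|\ge2^{1-D}c\,\|Z\|,\qquad Z\in V.
$$
Suppose that $\|Y\|=1$ and $\|S_vY\|>1/2$. As $u$ runs over the prefixes of $v$, the $|v|+1$ points $S_uY$ have norms in $(1/2,1]$. By the last inequality they are $2^{-D}c$-separated. Hence $|v|<L:=\lceil(1+2^{D+1}/c)^D\rceil$ by \eqref{vol}. Thus $S_v|_V$ has norm at most $1/2$ when $|v|=L$, and the upper bound follows.
\end{proof}

Call $g:V\to\C$ {\em band-limited} if $g(Y)=\int\ee(\ell(Y))\,d\nu(\ell)$ for a probability measure $\nu$ on the ball $\{\|\ell\|\le 2\}$ of the dual space $V^*$. Define
$$
M_q(g)=\sup\Bigl\{\sum_{Y\in\Lambda}|g(Y)|^q:\ \Lambda\subset V\text{ is $1$-separated}\Bigr\}.
$$
Let $\Lk$ be the transfer operator suggested by \eqref{rec}, whose powers are
$$
\Lk^kg(Y)=\sum_{|v|=k}p_v\,\ee(Y(vo))\,g(S_vY).
$$
The point of the next lemma is that $C_1$ does not depend on $k$.

\begin{lemma}\label{lem-key}
There is $C_1=C_1(D,\kappa)\ge2$ with the following property. For every $k\in\N$ there is $q=q(D,\kappa,k)\ge D+1$ such that $M_q(\Lk^kg)\le C_1M_q(g)$ for all band-limited $g$.
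\end{lemma}

Let us see how the proposition follows. Put $n=\dim V$. An Auerbach basis provides $\ell_1,\dots,\ell_n\in V^*$ of norm one with $\|Y\|\le\sum_i|\ell_i(Y)|$. Let
$$
g_0(Y)=\prod_{i=1}^n\frac{\sin(2\pi\ell_i(Y)/n)}{2\pi\ell_i(Y)/n}.
$$
This is the Fourier transform of the uniform measure on $\{\sum t_i\ell_i:|t_i|\le1/n\}$, a subset of the unit ball of $V^*$. We have $|g_0(Y)|\le\min\{1,D^2/\|Y\|\}$, so by \eqref{vol},
$$
M_q(g_0)\le M_{D+1}(g_0)=O_D(1)\qquad\text{for } q\ge D+1.
$$
Every $g_N=\Lk^Ng_0$ is band-limited, since the functional $Y\mapsto Y(vo)+\ell(S_vY)$ has norm at most $2$ when $\|\ell\|\le1$. Both $g_0$ and $F_{\pb}$ are $2\pi$-Lipschitz and equal $1$ at the origin. By \eqref{rec} and Lemma~\ref{lem-unif},
\begin{equation}\label{gN}
|g_N(Y)-F_{\pb}(Y)|\le4\pi\,2^{-\lfloor N/L\rfloor}\|Y\|.
\end{equation}

Choose $k\ge4L\delta^{-1}\log_2C_1$, take $q$ from Lemma~\ref{lem-key}, and put $\eps=\min\{1,\delta/(2q)\}$. Let $N$ be the least multiple of $k$ with $N\ge L(2\log_2T+6)$. Then
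$$
M_q(g_N)\le C_1^{N/k}M_q(g_0)=O(T^{\delta/2}).
$$
For $\|Y\|\le T$ the right side of \eqref{gN} is at most $1/(2T)$. So $|g_N|\ge T^{-\eps}/2$ on the set in the proposition, and a maximal $1$-separated subset of it has at most $2^qT^{\eps q}M_q(g_N)=O(T^\delta)$ points. This proves Proposition~\ref{prop-flat}, given Lemma~\ref{lem-key}.

To prove that lemma we use Peetre's maximal function \cite{Pee},
$$
g^*(Y)=\sup_{Z\in V}\frac{|g(Y+Z)|}{1+\|Z\|}\ \ge\ |g(Y)|.
$$
The following properties are standard. We include the proofs to keep track of the constants.

\begin{lemma}\label{lem-max}
Let $g$ be band-limited.

{\bf (i)} There is an absolute constant $C_0$ such that $|g(Y+Z)-g(Y)|\le C_0\|Z\|\,g^*(Y)$ whenever $\|Z\|\le1$.

{\bf (ii)} If $q\ge D+1$, $0<\rho\le1$ and $\Lambda\subset V$ is $\rho$-separated, then $\sum_{Y\in\Lambda}g^*(Y)^q\le C_D\rho^{-D}M_q(g)$, where $C_D\ge1$ depends only on $D$.
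\end{lemma}

\begin{proof}
(i) Fix a Schwartz function $\psi$ on $\R$ with $\widehat\psi=1$ on $[-2,2]$. For $Z\ne0$ let $h(t)=g(Y+tZ/\|Z\|)$. Then $h=h*\psi$ and $|h(t)|\le(1+|t|)g^*(Y)$. Hence for $|t|\le1$,
$$
|h'(t)|=|h*\psi'(t)|\le g^*(Y)\int(2+|s|)\,|\psi'(s)|\,ds.
$$

(ii) Let $\Lambda_0$ be a maximal $1$-separated subset of $V$. For $Z\in\Lambda_0$ let $b_Z$ be the maximum of $|g|$ on the closed unit ball about $Z$. By \eqref{vol} and greedy coloring, $\Lambda_0$ splits into $7^D$ sets which are $3$-separated. For each of them, the points at which the maxima are attained, one per ball, are $1$-separated. Thus $\sum_Zb_Z^q\le7^DM_q(g)$. Since the balls cover $V$,
$$
g^*(Y)^q\le\sum_{Z\in\Lambda_0}b_Z^q\,\max\{1,\|Y-Z\|\}^{-D-1}.
$$
For fixed $Z$, the sum of the last factor over $Y\in\Lambda$ is $O_D(\rho^{-D})$, by \eqref{vol} applied to dyadic radii.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem-key}]
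Choose $\tau>0$ with
\begin{equation}\label{tau}
2(C_0+2)\tau<c/4.
\end{equation}
By Lemma~\ref{lem-unif} there is $n_0$ such that $S_v|_V$ has norm at most $\tau$ when $|v|\ge n_0$. Put $\rho=c^{n_0+1}/4$. These three constants depend only on $D$ and $\kappa$.

Now fix $k$ and let $\eta=\kappa^k\tau^2$. Sums over $v$ below run over words of length $k$. Write
$$
z_v(Y)=\ee(Y(vo))\,g(S_vY),\qquad z(Y)=\sum_vp_vz_v(Y)=\Lk^kg(Y),
$$
and
$$
G(Y)=\Bigl(\sum_vp_v\,g^*(S_vY)^2\Bigr)^{1/2}.
$$
We have the identity
$$
G(Y)^2-|z(Y)|^2=\sum_vp_v|z_v(Y)-z(Y)|^2+\sum_vp_v\bigl(g^*(S_vY)^2-|z_v(Y)|^2\bigr),
$$
in which every term on the right is nonnegative. Call $Y$ {\em resonant} if $G(Y)^2<(1+\eta)|z(Y)|^2$. For resonant $Y$ we have $z(Y)\ne0$. Since $p_v\ge\kappa^k$, the identity also gives
\begin{equation}\label{res}
|z_v(Y)-z(Y)|\le\tau|z(Y)|,\qquad g^*(S_vY)\le2|z(Y)|\qquad\text{for all }|v|=k.
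\end{equation}

The following claim plays the role of the uniqueness step in the Erd\H{o}s--Kahane argument.

\smallskip
\noindent{\bf Claim.} {\em If $Y,Y'$ are resonant and $\|Y-Y'\|\ge1$, then $\|S_vY-S_vY'\|\ge\rho$ for all $|v|=k$.}
\smallskip

Let $Z=Y'-Y$, and choose $\gamma\in\R$ so that $z(Y')/z(Y)$ is a positive multiple of $\ee(\gamma)$. Consider first any word $v$ of length $k$ with $\|S_vZ\|\le\tau$. By Lemma~\ref{lem-max}(i) and \eqref{res},
$$
|g(S_vY')-g(S_vY)|\le2C_0\tau|z(Y)|.
$$
Using \eqref{res} for both $Y$ and $Y'$, we obtain
$$
z(Y')(1+\theta')=z_v(Y')=\ee(Z(vo))\,z(Y)(1+\theta),
$$
with $|\theta'|\le\tau$ and $|\theta|\le(2C_0+1)\tau<1$. Since $|\arg(1+\theta)|\le\frac\pi2|\theta|$, and likewise for $\theta'$, it follows that $\dist(Z(vo)-\gamma,\Z)\le(C_0+1)\tau$. The oscillation of $Z$ on $[v]$ is at most $\tau$, so
\begin{equation}\label{phase}
\dist(Z(\omega)-\gamma,\Z)\le(C_0+2)\tau\qquad\text{for all }\omega\in[v].
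\end{equation}

Suppose now that the claim fails, so that $\|S_{v_0}Z\|<\rho$ for some $v_0$ of length $k$. Let $u$ be the shortest prefix of $v_0$ with $\|S_uZ\|\le1/4$. It is nonempty, and by Lemma~\ref{lem-unif},
\begin{equation}\label{osc}
c/4\le\|S_uZ\|\le1/4.
\end{equation}
Moreover $\rho>\|S_{v_0}Z\|\ge c^{k-|u|+1}/4$, so $k-|u|>n_0$. Therefore {\em every} word $v$ of length $k$ beginning with $u$ satisfies $\|S_vZ\|\le\tau$, and \eqref{phase} holds on all of $[u]$. But $\|S_uZ\|$ is a difference of two values of $Z$ on $[u]$. It is thus within $2(C_0+2)\tau$ of an integer, contrary to \eqref{tau} and \eqref{osc}. The claim is proved.

\smallskip
Let $\Lambda\subset V$ be $1$-separated and let $q\ge D+1\ge2$. By Jensen's inequality, $G(Y)^q\le\sum_vp_v\,g^*(S_vY)^q$. By the claim, each $S_v$ maps the resonant points of $\Lambda$ injectively onto a $\rho$-separated set. Since $|z|\le G$, Lemma~\ref{lem-max}(ii) gives
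$$
\sum_{Y\in\Lambda\ \text{resonant}}|z(Y)|^q\le C_D\rho^{-D}M_q(g).
$$
At the other points $|z|\le(1+\eta)^{-1/2}G$. By Lemma~\ref{lem-unif}, each $S_v$ maps $\Lambda$ injectively onto a $c^k$-separated set. Hence
$$
\sum_{Y\in\Lambda\ \text{not resonant}}|z(Y)|^q\le(1+\eta)^{-q/2}\,C_D\,c^{-kD}M_q(g).
$$
Take $q$ so large that $(1+\eta)^{-q/2}c^{-kD}\le1$. The lemma follows with $C_1=2C_D\rho^{-D}$.
\end{proof}

This finishes the proof of Theorems~\ref{th-main} and \ref{th-quant}. Theorem~\ref{th-flat} follows as well: apply Proposition~\ref{prop-flat} to $V_0(\Phi)=\{Y_{\Phi,\xi}:\xi\in\R^d\}$. This space is admissible by \eqref{adm}, and $\|Y_{\Phi,\xi}\|$ is comparable to $|\xi|$ by \eqref{dict} and \eqref{lower}.

\subsection{Proof of Theorem~\ref{th-irred}}
We recover the IFS from the function $Y_{\Phi,\xi}$ by the Hankel matrix construction of realization theory; cf.\ \cite{Fli}. For a list of words $\bw=(u_1,\dots,u_d;v_1,\dots,v_d)$ and $Y\in\Ck$, form the matrices and column vectors
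$$
Q=\bigl(S_{v_i}Y(u_lo)\bigr)_{i,l},\qquad Q_j=\bigl(S_{v_ij}Y(u_lo)\bigr)_{i,l},\qquad h_j=\bigl(S_{v_i}Y(jo)\bigr)_i .
$$
When $Q$ is invertible, put $\Psi_\bw(Y)=(Q^{-1}Q_j,\,Q^{-1}h_j)_{j\le m}$. This is a rational function of finitely many values of $Y$, homogeneous of degree zero.

For $Y=Y_{\Phi,\xi}$, let $X$ be the matrix with rows $A^t_{v_i}\xi$ and $U$ the matrix with columns $\Pi_\Phi(u_lo)$. By \eqref{dict} we have $Q=XU$, $Q_j=XA_jU$ and $h_j=Xa_j$. So if $X$ and $U$ are invertible,
\begin{equation}\label{hankel}
\Psi_\bw(Y_{\Phi,\xi})=(U^{-1}A_jU,\,U^{-1}a_j)_{j\le m}=:\Phi^U,
\end{equation}
which is a conjugate of $\Phi$.

Given $\kappa$ and $\delta$, take $\Yk_T$ from Proposition~\ref{prop-cover}, with $T$ a large power of $2$. Let
$$
\Fk(\kappa,\delta)=\bigcup_\bw\ \bigcap_{T_0}\ \bigcup_{T\ge T_0}\ \bigcup_{Y'\in\Yk_T}B\bigl(\Psi_\bw(Y'),T^{-1/2}\bigr),
$$
where undefined terms are omitted. Then $\Dh\Fk(\kappa,\delta)\le2\delta$, so the set $\Fk=\bigcup_{M\ge2}\bigcap_{k\ge2}\Fk(1/M,1/k)$ has dimension zero.

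Suppose that $\Phi$ is affinely and linearly irreducible and $\mu(\Phi,\pb)\notin\Dsc_d$. We may assume that $\Phi\in H$ and $\pb\ge\kappa$, with $\kappa=1/M$. The points $\Pi_\Phi(uo)$ are dense in the attractor, so we can fix $u_1,\dots,u_d$ for which $U$ is invertible. It suffices to show that $\Phi^U\in\Fk(\kappa,\delta)$ for every $\delta$.

We have \eqref{approx} for infinitely many $T$. Pass to a subsequence along which $\xi/|\xi|$ tends to a unit vector $\zeta$. The transposes $A_j^t$ also act irreducibly, so there are words $v_1,\dots,v_d$ for which the vectors $A^t_{v_i}\zeta$ form a basis. For the resulting $\bw$, the map $\Psi_\bw$ is defined and Lipschitz in a neighborhood of $Y_{\Phi,\zeta}$ in $\Ck$. Both $Y_{\Phi,\xi}/|\xi|$ and $Y'/|\xi|$ eventually lie in this neighborhood, and they are at most $8/T$ apart. By homogeneity and \eqref{hankel}, $|\Psi_\bw(Y')-\Phi^U|=O(1/T)$ along the subsequence. Hence $\Phi^U\in\Fk(\kappa,\delta)$. \qed

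\subsection{Proof of Theorem~\ref{th-noinv}}
We follow the scheme of \cite{BKS} and combine Theorem~\ref{th-flat} with a non-concentration estimate. The estimate is an instance of the regularity results of Gorodetski, Kleptsyn and Monakov \cite{GKM}; we give a short proof. Write $B_j=A_j^t$, and equip $\RP$ with the angular metric.

\begin{lemma}\label{lem-nc}
If the $B_j$ have no common invariant probability measure on $\RP$, there are $K,\sigma>0$ such that for all large $n$ and all $x,y\in\RP$,
$$
\Prob_{\pb}\bigl\{\dist(B_{\omega_n}\cdots B_{\omega_1}x,\,y)\le e^{-Kn}\bigr\}\le2e^{-\sigma n}.
$$
\end{lemma}

\begin{proof}
Consider the linear space of functions $\sum_jp_j(\varphi_j\circ B_j-\varphi_j)$, where the $\varphi_j$ are real Lipschitz functions on $\RP$. If it contained no strictly positive function, the Hahn--Banach theorem would give a probability measure annihilating it. That measure would be invariant under each $B_j$. So we can fix the $\varphi_j$ such that this sum is at least $1$ everywhere. Let $\varphi=\sum_jp_j\varphi_j$.

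Run one orbit forwards from $x_0=x$ by $x_k=B_{\omega_k}x_{k-1}$, and another backwards from $y_n=y$ by $y_{k-1}=B_{\omega_k}^{-1}y_k$. Put
$$
W=\sum_{k=1}^n\bigl(\varphi_{\omega_k}(x_k)-\varphi(x_{k-1})\bigr),\qquad W'=\sum_{k=1}^n\bigl(\varphi_{\omega_k}(y_k)-\varphi(y_k)\bigr).
$$
The $k$-th term of $W$ has conditional mean at least $1$ given $\omega_1,\dots,\omega_{k-1}$. The $k$-th term of $W'$ has conditional mean zero given $\omega_{k+1},\dots,\omega_n$. All terms are uniformly bounded. By the Azuma--Hoeffding inequality, $W\ge2n/3$ and $W'\le n/3$ outside an event of probability at most $2e^{-\sigma n}$.

Choose $K\ge1$ so that $e^K/2$ bounds the Lipschitz constants of the maps $B_j^{-1}$ of $\RP$. If $\dist(x_n,y)\le e^{-Kn}$, then $\dist(x_k,y_k)\le2^{-n}$ for all $k$. In that case
$$
W-W'=\varphi(x_n)-\varphi(x_0)+O(n2^{-n})=O(1),
$$
and for large $n$ we are in the exceptional event.
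\end{proof}

Let $\Phi$ be $\kappa$-bounded, let $T=|\xi|$ be large, and put
$$
n=\Bigl\lfloor\frac{\log T}{2K+2\log(1/\kappa)}\Bigr\rfloor .
$$
For $|v|=n$ we have $T^{1/2}e^{Kn}\le\kappa^nT\le|A_v^t\xi|\le T/\kappa$. So any two of these vectors that lie in the same unit ball have directions within $e^{-Kn}$ of each other. By Lemma~\ref{lem-nc}, the words $v$ with $A_v^t\xi$ in a given unit ball have total weight $O(T^{-2\delta})$, for some $\delta>0$ independent of $\xi$. Theorem~\ref{th-flat}, applied with this $\delta$ at scale $T/\kappa$, yields
$$
|\muhat(\xi)|\le\sum_{|v|=n}p_v\,|\muhat(A_v^t\xi)|\le T^{-\eps}+O(T^{-\delta}).
$$
This is the first assertion. For the second we use Furstenberg's lemma \cite{Fur}: a subgroup of $PGL(d,\R)$ which preserves a probability measure on $\RP$ is either relatively compact or not totally irreducible. Both alternatives are preserved under transposition. \qed

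\subsection{Proof of Proposition~\ref{prop-sharp}}
As in \cite[Section 5]{PSS} and \cite{BB}, we use Baire category. The set of $\lam$ with $\nu_\lam\notin\Dsc_1$ equals
$$
\bigcap_{k\ge1}\ \bigcup_{\xi>k}\bigl\{\lam:\ |\widehat{\nu_\lam}(\xi)|>\xi^{-1/k}\bigr\},
$$
so it is a $G_\delta$. The numbers $2^s3^t$ with $s,t\in\Z$ are dense in $(0,\infty)$. It is therefore enough to show that $\nu_\lam\notin\Dsc_1$ for each $\lam=2^s3^t\in(1/b,1)$.

Let $W_k$ be the number of ones minus the number of twos among $\omega_1,\dots,\omega_k$. The product of the first $k$ contraction ratios is $r_k=\lam^{W_k}b^{-(k-W_k)/2}$, and $\nu_\lam$ is the law of
$$
X=\sum_{k\ge0}r_k\,(\omega_{k+1}-1).
$$
Let $n$ be large, $l=\lceil n^{2/3}\rceil$ and $J=32^l$. By Kolmogorov's inequality, with probability at least $1/2$ we have $|W_k|\le n^{3/5}$ for all $k\le3n$. On this event, for $k\le3n$,
$$
b^nr_k=2^{x_k}3^{y_k}\quad\text{with integers}\quad x_k,\,y_k=K(n-k/2)+O(n^{3/5}).
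$$
We split the series for $b^nX$ into three parts.
\begin{itemize}
\item The terms with $k<2n-2l$ are integers.
\item The terms with $k\ge2n+2l$ have sum $O(b^nr_{2n+2l})\le b^{-l+o(l)}\le1/(2J)$, since $b\ge36$.
\item The remaining terms are determined by $W_{2n-2l}$ and $4l$ letters of $\omega$, so their sum takes at most $2n\cdot16^l$ values.
\end{itemize}
Hence there is an arc $I\subset\R/\Z$ of length $1/(2J)$ with
$$
\Prob\{b^nX\bmod1\in I\}\ge(4n\cdot16^l)^{-1}.
$$

The Fej\'er kernel $\sum_{|h|<J}(1-|h|/J)\ee(hx)$ is nonnegative, and it is at least $J/3$ for $|x|\le1/(2J)$. If $\nu_\lam\in\Dsc_1(\alpha)$, it follows that
$$
\Prob\{b^nX\bmod1\in I\}\le\frac3J\sum_{|h|<J}|\widehat{\nu_\lam}(hb^n)|=O(32^{-l}+b^{-\alpha n}).
$$
Since $\log n=o(l)$ and $l=o(n)$, the two bounds are incompatible for large $n$. \qed

\end{document}
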